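\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Frac}{\operatorname{Frac}}

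\begin{document}
\title{On a Mod $p$ Form of the Allday--Halperin Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $(\Z/p)^r$ acts freely on a finite complex whose mod $p$ loop space homology has polynomial growth of degree $k$, and the complex is $5(k+1)^2p^k$-connected, then $r \le k$. The proof compares two filtrations on the Morava $E$-theory of a classifying space, one coming from the formal group and one from a free loop space.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $p$ be a prime, and let $X$ be a simply connected finite complex. A basic problem in transformation groups is to bound, in terms of the homotopy type of $X$, the rank of an elementary abelian $p$-group that acts freely on $X$. For tori there is such a bound, due to Allday--Halperin \cite{AH}: if $\pi_*(X) \otimes \Q$ is finite dimensional and a torus of dimension $r$ acts on $X$ with finite stabilizers, then
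$$r \le \dim \pi_{\mathrm{odd}}(X) \otimes \Q - \dim \pi_{\mathrm{even}}(X) \otimes \Q.$$
In particular, $r \le \dim \pi_{\mathrm{odd}}(X) \otimes \Q$. By the Milnor--Moore theorem, this last number is the degree of polynomial growth of $H_*(\Omega X; \Q)$. Unlike the homotopy groups, it has an evident counterpart mod $p$:

\begin{defn}
\label{growth}
For a space $Y$ and an integer $d \ge 0$, set $b_d(Y) := \sum_{i \le d} \dim H^i(Y; \F_p)$. Given an integer $k \ge 0$, a simply connected space $X$ has \emph{loop growth at most $k$} if $b_d(\Omega X) = O(d^k)$ as $d \to \infty$.
\end{defn}

The finite complexes that satisfy this condition for some $k$ are the $\F_p$-elliptic spaces studied by F\'elix--Halperin--Thomas (\cite{FHT}). One may ask whether $r \le k$ whenever $(\Z/p)^r$ acts freely on such a space. A simply connected product of $k$ spheres has loop growth at most $k$, and for these spaces the question is a long-standing conjecture; see the survey \cite{AD} for its history.

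\begin{conj}[The rank conjecture]
\label{conj}
If $(\Z/p)^r$ acts freely on a finite complex homotopy equivalent to $S^{n_1} \times \cdots \times S^{n_k}$, then $r \le k$.
\end{conj}

The following cases of Conjecture~\ref{conj} are in the literature:
\begin{itemize}
\item $k \le 2$ (Smith, Heller \cite{Heller})
\item $p$ is odd and $n_1 = \cdots = n_k$ (Adem--Browder \cite{AB}, extending Carlsson \cite{Carlsson})
\item $p > 3(n_1 + \cdots + n_k)$ (Hanke \cite{Hanke})
\item the $n_i$ are large compared with $p$, $k$, and the differences $|n_i - n_j|$ (Okutan--Yal\c{c}\i n \cite{OY})
\item $p = 2$ (by VandeBogert's proof of Carlsson's conjecture at that prime, \cite{VB})
\end{itemize}

We answer the question for every $\F_p$-elliptic space whose connectivity exceeds an explicit function of $p$ and $k$. No assumption is made on the cohomology ring, on the dimension, or on the action in homology, and the action may have isotropy. Write $\rk_p(G)$ for the largest rank of an elementary abelian $p$-subgroup of a finite group $G$, and set
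$$N(p,r) := 5r^2p^{r-1}.$$

\begin{thm}
\label{main}
Let $G$ be a finite group, and let $X$ be a finite dimensional $G$-CW complex such that $H^*(X; \F_p)$ is finite dimensional. Let $k, h \ge 0$ be integers. Assume that $X$ is $N(p, k+h+1)$-connected, that $X$ has loop growth at most $k$, and that $\rk_p(G_x) \le h$ for all $x \in X$. Then $\rk_p(G) \le k + h$.
\end{thm}

Call $X$ a \emph{tower of spheres of dimensions $n_1, \dots, n_k$} if there are fibrations $X \simeq X_k \to \cdots \to X_1 \to X_0 = *$ in which $X_i \to X_{i-1}$ has homotopy fiber $S^{n_i}$.

\begin{cor}
\label{towers}
Suppose $(\Z/p)^r$ acts freely and cellularly on a finite dimensional CW complex that is a tower of $k$ spheres, each of dimension greater than $5(k+1)^2p^k$. Then $r \le k$.
\end{cor}

The closest earlier result is that of Okutan--Yal\c{c}\i n (\cite{OY} Theorems 1.2 and 5.1). It concerns products of spheres, and its threshold depends on the differences of their dimensions. Corollary~\ref{towers} removes that dependence, and it allows arbitrary twisting.

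\begin{rem}
\label{limits}
We do not settle Conjecture~\ref{conj} in full: our argument gives no bound when one of the spheres has small dimension. In fact, Theorem~\ref{main} is false if $X$ is only assumed to be simply connected.
\begin{itemize}
\item The Lie group $G_2$ contains $(\Z/2)^3$, which acts on it freely by translations. By Bott's theorem \cite{Bott}, $H_*(\Omega G_2; \Z)$ is torsion-free, so $G_2$ has loop growth at most $2$.
\item For any $p$, the Heisenberg representation gives an action of $(\Z/p)^{2n}$ on $\C P^{p^n - 1}$, a space of loop growth at most $1$. The stabilizers are isotropic for the commutator pairing, so they have rank at most $n$. For $n \ge 2$, one has $2n > 1 + n$.
\end{itemize}
\end{rem}

The idea of the proof is to show that the $S^1$-equivariant cohomology of the free loop space $LX$ must be large. Let $G = (\Z/p)^r$, and let $E$ be Morava $E$-theory of height $r$. The ring $E^0(BG \times BS^1)$ maps onto a regular local ring of dimension $r+1$, so each of its elements has an order of vanishing. We show that a class which dies on a high skeleton of the Borel construction of $LX$ must vanish to proportionally high order. This forces the $d$-skeleton to carry about $d^{r+1}$ cohomology classes. Polynomial growth of $H_*(\Omega X; \F_p)$ allows only about $d^{k+h+1}$.

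The heuristic behind this is Goodwillie's theorem that periodic cyclic homology is rationally insensitive to nilpotent extensions (\cite{Goodwillie}). Integrally that statement has factorials in its denominators, and the connectivity of $X$ is what pays for them. To turn orders of vanishing into a count of classes, we take coefficients in one of the finite complexes that show the chromatic Smith theorem to be sharp (\cite{BHNNNS}, \cite{KL}).

Section~\ref{Etheory} contains the facts we need about $E$-theory, and Section~\ref{filtration} treats the skeletal filtration. The two filtrations are compared in Section~\ref{loops}; the key statement is Proposition~\ref{compare}. Theorem~\ref{main} and Corollary~\ref{towers} are deduced in Section~\ref{proof}.

\section{Morava $E$-theory of elementary abelian groups}
\label{Etheory}

Until Section~\ref{proof}, we fix $r \ge 1$ and set $G := (\Z/p)^r$. Let $\T \subseteq \C$ be the unit circle, and set $\Gamma := G \times \T$. Choose a basis $\chi_1, \dots, \chi_r$ of the character group of $G$. For $l \in \Z$, let $\C(l)$ be the character $z \mapsto z^l$ of $\T$. We regard all of these as representations of $\Gamma$. The Borel construction of a $\Gamma$-space $Z$ is denoted $Z_{h\Gamma}$.

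\subsection{Euler classes and their orders of vanishing}

The material in this subsection is standard; see Section 5 of \cite{HKR} and Section 4 of \cite{Drinfeld}.

Let $E$ be the even, 2-periodic Morava $E$-theory associated to the Honda formal group of height $r$ over $\F_p$. Its coefficient ring $E^0 = \Z_p[[u_1, \dots, u_{r-1}]]$ is a complete regular local ring of dimension $r$, with maximal ideal $\m$ and residue field $\F_p$. Fix a complex orientation, normalized so that Euler classes lie in degree $0$. Let $[l](x)$ denote the $l$-series of the resulting formal group law.

The coefficients of $x, x^2, \dots, x^{p^r - 1}$ in $[p](x)$ generate $\m$, and the coefficient of $x^{p^r}$ is a unit. By Weierstrass preparation, $[p](x)$ is a unit of $E^0[[x]]$ times a monic polynomial $g(x)$ of degree $p^r$ whose lower coefficients generate $\m$.

For a complex representation $V$ of $\Gamma$, let $e(V) \in E^0(B\Gamma)$ be its Euler class. Set $y_i := e(\chi_i)$ and $t := e(\C(1))$, so that $e(\C(l)) = [l](t)$. One has $E^1(B\Gamma) = 0$ and
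$$\cO := E^0(B\Gamma) = E^0[[y_1, \dots, y_r, t]] / ([p](y_1), \dots, [p](y_r)).$$
This is a complete Noetherian local ring with residue field $\F_p$, and it is flat over $E^0$. Set $I := (y_1, \dots, y_r, t) \subseteq \cO$.

Let $D$ be the ring generated over $E^0$ by the roots of $g$ in an algebraic closure of $\Frac(E^0)$. It is a domain that is finite over $E^0$, so it is a complete local ring of dimension $r$, and the roots lie in its maximal ideal. The derivative of $[p](x)$ is $p$ times a unit, so the roots are distinct. Under the formal group law they form an $\F_p$-vector space of order $p^r$. Choose a basis $\alpha_1, \dots, \alpha_r$ of this vector space.

Every root is a power series over $E^0$ in the $\alpha_i$ with no constant term. Hence $g(x) \equiv x^{p^r}$ modulo $(\alpha_1, \dots, \alpha_r)$, and so this ideal contains $\m$. It follows that $D/(\alpha_1, \dots, \alpha_r) = \F_p$. Therefore
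$$A := D[[t]]$$
is a regular local ring of dimension $r+1$, with maximal ideal $\fa = (\alpha_1, \dots, \alpha_r, t)$. Sending $y_i$ to $\alpha_i$ defines a surjection of $E^0[[t]]$-algebras $\cO \to A$, which carries $I$ onto $\fa$. The Euler classes of the nontrivial characters of $G$ map to the nonzero roots of $g$.

For $x \in A$, set $v(x) := \sup\{ n : x \in \fa^n \}$. Since $A$ is regular, $v(xx') = v(x) + v(x')$. For $x \in \cO$, we write $v(x)$ for the value of $v$ on the image of $x$ in $A$.

\begin{lem}
\label{cost}
Let $s \ge 1$, and set $U_s := \C(1) \oplus \C(2) \oplus \cdots \oplus \C(s)$. Then $v(e(U_s)) \le 2p^{r-1}s$.
\end{lem}

\begin{proof}
A nonzero root $\alpha$ of $g$ is congruent modulo $\fa^2$ to $\sum_i a_i \alpha_i$, where the integers $a_i$ are not all divisible by $p$. Thus $v(\alpha) = v(t - \alpha) = 1$. For $x \in \fa$, one has
$$v([p](x)) = v(x) + \sum_{\alpha \ne 0} v(x - \alpha).$$
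If $x = t$, or if $v(x) \ge 2$, the right-hand side equals $v(x) + p^r - 1$. If $l$ is prime to $p$, then $[l](x)$ is a unit times $x$. By induction on $\ord_p(l)$, we obtain
$$v([l](t)) = 1 + (p^r - 1)\ord_p(l)$$
for all $l \ge 1$. Since $\ord_p(s!) \le s/(p-1)$,
$$v(e(U_s)) = s + (p^r - 1)\ord_p(s!) \le \Big(1 + \frac{p^r - 1}{p-1}\Big)s \le 2p^{r-1}s. \qedhere$$
\end{proof}

\subsection{A variant with finite coefficients}

We use the following result. It expresses the fact that passing to $G$-fixed points can lower the chromatic type of a finite complex by as much as $r$. Here $K(n)$ is Morava $K$-theory at $p$, and $K(0)$ is rational homology.

\begin{thm}[\cite{BHNNNS}; see also \cite{KL}]
\label{W}
There exists a finite based $G$-CW complex $W$ such that $\widetilde{K(r-1)}_*(W) = 0$ and $\widetilde{H}_*(W^G; \Q) \ne 0$.
\end{thm}

Fix such a complex $W$, and let $\T$ act on it trivially. Set
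$$M := \widetilde{E}^0(W) \oplus \widetilde{E}^1(W).$$
This is a \emph{finite} abelian $p$-group. Indeed, the finite $p$-local spectra whose $E$-cohomology is finite in each degree form a thick subcategory, which contains a generalized Moore spectrum of type $r$. By the thick subcategory theorem of Hopkins--Smith \cite{HS}, it contains every $K(r-1)$-acyclic finite $p$-local spectrum.

Write $|M| = p^\ell$. Since $G$ is a $p$-group, the $G$-module $M$ has a filtration with $\ell$ subquotients, each isomorphic to the trivial module $\F_p$.

\begin{defn}
For a $\Gamma$-space $Z$, set
$$\cH(Z) := \bigoplus_{j = 0, 1} E^j\big((Z \times W)_{h\Gamma}, (Z \times *)_{h\Gamma}\big).$$
\end{defn}

This is the $E$-cohomology of a bundle over $Z_{h\Gamma}$ with fiber $W$, relative to a section. It is contravariant in $Z$, and it is a module over $E^0(Z_{h\Gamma})$, hence over $\cO$. The same definition applies to pairs of $\Gamma$-spaces.

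Although $M$ is finite, the module $\cH(*)$ is large:

\begin{lem}
\label{functional}
The $\cO$-module $\cH(*)$ is finitely generated, and there is a nonzero $\cO$-linear map $\lambda: \cH(*) \to A$.
\end{lem}

\begin{proof}
Every subgroup $H \subseteq G$ is a direct factor, so $E^*(B(H \times \T))$ is a quotient of $E^*(B\Gamma)$. Finite generation follows by induction on the cells of $W$.

Let $\Delta \in \cO$ be the product of the Euler classes of the nontrivial characters of $G$. A proper subgroup $H$ lies in the kernel of one of these characters, so $\Delta$ annihilates $E^*(B(H \times \T))$. By induction on the cells of $W$ outside $W^G$, the restriction map
$$\cH(*) \to \bigoplus_{j = 0,1} \widetilde{E}^j(W^G \wedge B\Gamma_+) \cong \big(\widetilde{E}^0(W^G) \oplus \widetilde{E}^1(W^G)\big) \otimes_{E^0} \cO$$
becomes an isomorphism after inverting $\Delta$. The K\"unneth isomorphism used here holds because $W^G$ is finite and $\cO$ is flat over $E^0$.

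Since $\widetilde{H}_*(W^G; \Q) \ne 0$, the $E^0$-module $\widetilde{E}^0(W^G) \oplus \widetilde{E}^1(W^G)$ has positive rank. The map $E^0 \to A$ is injective, and $\Delta$ has nonzero image in $A$. Hence $\cH(*) \otimes_\cO \Frac(A) \ne 0$, and there is a nonzero $\cO$-linear map $\cH(*) \to \Frac(A)$. Its image is finitely generated, so we may clear denominators.
\end{proof}

\section{The skeletal filtration}
\label{filtration}

Let $Z$ be a $\Gamma$-space. A class in $\cH(Z)$ can be pulled back along any map $K \to Z_{h\Gamma}$, giving a class in the relative $E$-cohomology of the induced bundle over $K$.

\begin{defn}
Let $F^d\cH(Z) \subseteq \cH(Z)$ be the $\cO$-submodule of classes whose pullback vanishes along every map to $Z_{h\Gamma}$ from a CW complex of dimension less than $d$.
\end{defn}

This filtration is natural in $Z$, and $F^0\cH(Z) = \cH(Z)$. By cellular approximation, it is the filtration by the skeleta of a CW model of $Z_{h\Gamma}$. The Atiyah--Hirzebruch--Serre spectral sequence therefore exhibits $F^i\cH(Z)/F^{i+1}\cH(Z)$ as a subquotient of $H^i(Z_{h\Gamma}; M)$, where the local system $M$ is pulled back from $BG$. Filtering $M$ by trivial modules, we obtain
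\begin{equation}
\label{upper}
\log_p \big| \cH(Z)/F^d\cH(Z) \big| \le \ell \cdot b_d(Z_{h\Gamma}).
\end{equation}

When $Z$ is a point, the skeletal filtration is controlled by the powers of $I$. The argument is the one Atiyah uses for the $K$-theory of a finite group in \cite{Atiyah}.

\begin{lem}
\label{adic}
There is an integer $C \ge 0$ such that $F^{2a}\cH(*) \subseteq I^{a - C}\cH(*)$ for all $a \ge C$.
\end{lem}

\begin{proof}
Write $F^d := F^d\cH(*)$. Let $B := \Z[Y_1, \dots, Y_r, T]$, with generators in degree $2$. Let $B$ act on $H^*(B\Gamma; M)$ through the first Chern classes of $\chi_1, \dots, \chi_r$ and $\C(1)$. The $B$-module $H^*(B\Gamma; \F_p)$ is finitely generated. Since $M$ has a finite filtration by copies of $\F_p$, the same is true of $H^*(B\Gamma; M)$.

Up to the periodicity unit, these Chern classes are the permanent cycles that detect $y_1, \dots, y_r, t$ in the Atiyah--Hirzebruch spectral sequence for $E^*(B\Gamma)$. The spectral sequence for $\cH(*)$ is a module over that one. Hence $\bigoplus_d F^d/F^{d+1}$ is a subquotient of $H^*(B\Gamma; M)$ as a graded $B$-module, with $Y_i$ and $T$ acting as multiplication by $y_i$ and $t$. It is therefore generated in degrees at most $2C$, for some $C$.

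Let $a \ge C$ and $d \ge 2a$. Every element of $F^d/F^{d+1}$ is a sum of generators multiplied by monomials with at least $a - C$ factors. Thus $F^d \subseteq I^{a-C}\cH(*) + F^{d+1}$, and by induction
$$F^{2a} \subseteq \bigcap_d \big( I^{a-C}\cH(*) + F^d \big).$$
The module $\cH(*)$ is finitely generated over a complete Noetherian local ring with finite residue field. It is therefore compact, and its submodules are closed. So the right-hand side equals $I^{a-C}\cH(*) + \bigcap_d F^d$.

Finally, $B\Gamma$ has a CW model with finite skeleta. Over each skeleton the cohomology groups in question are finite, because $M$ is. The $\lim^1$ term in the Milnor sequence therefore vanishes, which means that $\bigcap_d F^d = 0$.
\end{proof}

\section{Comparison of the filtrations}
\label{loops}

For a $G$-space $X$, the free loop space $LX := \operatorname{Map}(\T, X)$ is a $\Gamma$-space, with
$$((g, w) \cdot \gamma)(z) = g \cdot \gamma(wz).$$
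In this section we relate the skeletal filtration of $\cH(LX)$ to the function $v$. Set
$$m := 2rp^{r-1} + 1, \qquad \Sigma := S(\chi_1^{\oplus m}) \times \cdots \times S(\chi_r^{\oplus m}),$$
where $S(-)$ denotes the unit sphere. The group $G$ acts freely on the closed manifold $\Sigma$, and
\begin{equation}
\label{dimension}
\dim \Sigma = r(2m-1) = 4r^2p^{r-1} + r \le N(p,r).
\end{equation}

\subsection{Polynomial loops}
\label{polynomial}

Fix $s \ge 1$, and set $a := m(s+1)$. For $1 \le i \le r$, let $V_i$ be the vector space of polynomials
$$\gamma(z) = \xi_0 + \xi_1 z + \cdots + \xi_s z^s, \qquad \xi_j \in \C^m,$$
with squared norm $\sum_j |\xi_j|^2$. Let $(g,w) \in \Gamma$ send $\gamma(z)$ to $\chi_i(g)\gamma(wz)$. This makes $V_i$ a unitary representation of $\Gamma$ of dimension $a$.

For $\gamma \in S(V_i)$ and $z \in \T$, one has
$$|\gamma(z)|^2 = 1 + \sum_{l = 1}^s \big( c_l(\gamma)z^l + \overline{c_l(\gamma)}z^{-l} \big), \qquad c_l(\gamma) := \sum_{j = 0}^{s - l} \langle \xi_{j+l}, \xi_j \rangle,$$
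where the Hermitian product is linear in its first argument. The function $c_l$ is $G$-invariant and has weight $l$ for $\T$. So we have a $\Gamma$-map
$$\phi := (c_1, \dots, c_s): S(V_i) \to U_s.$$
If $\phi(\gamma) = 0$, then $|\gamma(z)| = 1$ for all $z \in \T$.

Now set
$$P := S(V_1) \times \cdots \times S(V_r) \times S(\C(1)^{\oplus a}).$$
This is a $(2a-2)$-connected closed manifold of dimension $(r+1)(2a-1)$. The group $\Gamma$ acts freely on $P$: an element fixing a point of the last factor lies in $G$, and an element of $G$ fixing a point of $S(V_i)$ lies in the kernel of $\chi_i$. Define two invariant open subsets of $P$:
\begin{itemize}
\item $P_0$ consists of the points $(\gamma_1, \dots, \gamma_r, \eta)$ such that no $\gamma_i$ has a zero on $\T$.
\item $P_1$ consists of the points $(\gamma_1, \dots, \gamma_r, \eta)$ such that $\phi(\gamma_i) \ne 0$ for some $i$.
\end{itemize}
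By the previous paragraph, $P = P_0 \cup P_1$. Normalizing each $\gamma_i$ pointwise gives a $\Gamma$-map
$$P_0 \to L\Sigma, \qquad (\gamma_1, \dots, \gamma_r, \eta) \mapsto \big( \gamma_1/|\gamma_1|, \dots, \gamma_r/|\gamma_r| \big).$$
Applying $\phi$ to each $\gamma_i$ gives a nowhere vanishing $\Gamma$-map $P_1 \to U_s^{\oplus r}$.

\subsection{Skeletal filtration and order of vanishing}

Let $\lambda$ and $C$ be as in Lemmas~\ref{functional} and~\ref{adic}. The cup product step in the next proof is the usual one in Borsuk--Ulam theorems; compare Fadell--Husseini \cite{FH}.

\begin{prop}
\label{compare}
Let $X$ be a $G$-space that receives a $G$-map from $\Sigma$. Let $s > C$ and $d \ge 2(r+1)m(s+1)$. If $f \in \cH(*)$ pulls back to an element of $F^d\cH(LX)$, then
$$v(\lambda(f)) \ge s - C.$$
\end{prop}

\begin{proof}
We use the notation of Section~\ref{polynomial}. There are $\Gamma$-maps $P_0 \to L\Sigma \to LX$, so $f$ pulls back to an element of $F^d\cH(P_0)$. Since $\Gamma$ acts freely, $(P_0)_{h\Gamma}$ is homotopy equivalent to the smooth manifold $P_0/\Gamma$, whose dimension is less than $2(r+1)a \le d$. Hence $f$ pulls back to zero in $\cH(P_0)$, and its image in $\cH(P)$ lifts to $\cH(P, P_0)$.

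The vector bundle over $(P_1)_{h\Gamma}$ associated to $U_s^{\oplus r}$ has a nowhere vanishing section. So the image of $e(U_s)^r$ in $E^0(P_{h\Gamma})$ lifts to $E^0(P_{h\Gamma}, (P_1)_{h\Gamma})$. The product of the two lifts lies in $\cH(P, P_0 \cup P_1) = 0$. Thus $e(U_s)^r f$ pulls back to zero in $\cH(P)$.

The fiber $P$ of $P_{h\Gamma} \to B\Gamma$ is $(2a-2)$-connected, so every map to $B\Gamma$ from a CW complex of dimension less than $2a$ lifts to $P_{h\Gamma}$. Together with Lemma~\ref{adic}, this gives
$$e(U_s)^r f \in F^{2a}\cH(*) \subseteq I^{a - C}\cH(*).$$
Applying $\lambda$, we find that $r \cdot v(e(U_s)) + v(\lambda(f)) \ge a - C$. By Lemma~\ref{cost}, $r \cdot v(e(U_s)) \le (m-1)s$. Therefore
$$v(\lambda(f)) \ge m(s+1) - (m-1)s - C \ge s - C. \qedhere$$
\end{proof}

\subsection{Growth of the free loop space}

\begin{thm}
\label{lower}
Let $X$ be a $G$-space that receives a $G$-map from $\Sigma$. There is an $\epsilon > 0$ such that
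$$b_d\big((LX)_{hG}\big) \ge \epsilon d^{\,r}$$
for all sufficiently large $d$.
\end{thm}

\begin{proof}
Choose $f_0 \in \cH(*)$ with $\lambda(f_0) \ne 0$, and set $C' := C + v(\lambda(f_0))$. Given $d$, let $s$ be the largest integer with $2(r+1)m(s+1) \le d$. Assume $d$ is so large that $s > C'$.

Let $J \subseteq \cO$ be the kernel of the map
$$\cO \to \cH(LX)/F^d\cH(LX)$$
that sends $x$ to the pullback of $xf_0$. If $x \in J$, Proposition~\ref{compare} gives $v(x) \ge s - C'$. So $\cO/J$ surjects onto $A/\fa^{s - C'}$. Since $A$ is regular of dimension $r+1$ with residue field $\F_p$, inequality~(\ref{upper}) yields
$$\binom{s - C' + r}{r+1} = \log_p \big| A/\fa^{s - C'} \big| \le \log_p |\cO/J| \le \ell \cdot b_d\big((LX)_{h\Gamma}\big).$$
The integer $s$ grows linearly with $d$, so the left-hand side is at least a positive constant times $d^{\,r+1}$ for large $d$.

The Serre spectral sequence of the fibration $(LX)_{hG} \to (LX)_{h\Gamma} \to B\T$ gives
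$$b_d\big((LX)_{h\Gamma}\big) \le (d+1) \cdot b_d\big((LX)_{hG}\big),$$
and the result follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $\rk_p(G) > k + h$, and set $r := k + h + 1$. Passing to a subgroup, we may assume $G = (\Z/p)^r$.

The manifold $\Sigma$ of Section~\ref{loops} is a free $G$-CW complex, of dimension at most $N(p,r)$ by~(\ref{dimension}). Since $X$ is $N(p,r)$-connected, a $G$-map $\Sigma \to X$ can be built one orbit of cells at a time. By Theorem~\ref{lower}, $b_d((LX)_{hG}) \ge \epsilon d^{\,r}$ for some $\epsilon > 0$ and all large $d$.

Evaluation at $1 \in \T$ gives a fibration
$$\Omega X \to (LX)_{hG} \to X_{hG}.$$
Since $X$ is simply connected, the fundamental group of the base is the $p$-group $G$. Each $H^j(\Omega X; \F_p)$ is finite dimensional, so it has a filtration by trivial $G$-modules. The Serre spectral sequence therefore gives
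$$b_d\big((LX)_{hG}\big) \le b_d(X_{hG}) \cdot b_d(\Omega X).$$

Because $X$ is finite dimensional with finite dimensional mod $p$ cohomology, Quillen's theorem applies (\cite{Quillen} Theorem 7.7). It says that $H^*(X_{hG}; \F_p)$ is a finitely generated algebra whose Krull dimension is the largest rank of a subgroup of $G$ with a fixed point in $X$. This rank is at most $h$, so $b_d(X_{hG}) = O(d^h)$. By hypothesis, $b_d(\Omega X) = O(d^k)$. Hence
$$b_d\big((LX)_{hG}\big) = O(d^{\,k+h}) = O(d^{\,r-1}),$$
which contradicts the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{towers}]
Let $X$ be the complex, and let $n_1, \dots, n_k$ be the dimensions of the spheres. Each $n_i$ exceeds $N(p, k+1)$, so $X$ is $N(p,k+1)$-connected. The Serre spectral sequences of the tower show that $H^*(X; \F_p)$ is finite dimensional. Those of the looped fibrations $\Omega S^{n_i} \to \Omega X_i \to \Omega X_{i-1}$, whose bases are simply connected, give
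$$b_d(\Omega X) \le \prod_{i = 1}^k b_d(\Omega S^{n_i}) \le (d+1)^k.$$
Now apply Theorem~\ref{main} with $h = 0$.
\end{proof}

\end{document}
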